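\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\hg}{\widehat g}
\newcommand{\hF}{\widehat F}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\ii}{\mathrm i}
\newcommand{\mca}{\mathcal A}
\newcommand{\mcb}{\mathcal B}
\newcommand{\mcd}{\mathcal D}
\newcommand{\mce}{\mathcal E}
\newcommand{\mcg}{\mathcal G}
\newcommand{\mci}{\mathcal I}
\newcommand{\mck}{\mathcal K}
\newcommand{\mcl}{\mathcal L}
\newcommand{\mcm}{\mathcal M}
\newcommand{\mco}{\mathcal O}
\newcommand{\mcp}{\mathcal P}
\newcommand{\mcr}{\mathcal R}
\newcommand{\mcu}{\mathcal U}
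\DeclareMathOperator{\ein}{Ein}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[Determination of electrovacuum space-times]{Determination of electrovacuum space-times and their electromagnetic fields from local measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein-Maxwell equations near an arbitrary globally hyperbolic solution of dimension $n\geq4$. An observer drives small electric currents in a thin tube around a time-like geodesic and records the fields in the tube. We prove that these measurements determine both the metric and the electromagnetic field in the whole intersection of the future and the past of the tube. Nothing is assumed about the topology, conjugate points, the background field or linearization stability. The same proof applies to gravitational sources, and in particular to the Einstein equations with no background matter.
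\end{abstract}

\maketitle

%==================================%
\section{Introduction}
Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the nonlinear interaction of waves can be used to recover a Lorentzian manifold from measurements near one world line. For the Einstein-scalar field equations, Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} determine the conformal class in a causal diamond, provided that four background scalar fields have independent differentials near the observer. Lassas, Uhlmann and Wang \cite[Theorem 1.1]{LUW} use electric currents as sources and treat simply connected vacuum space-times of dimension four. Uhlmann and Wang \cite{UW} determine the metric up to isometry for more general matter, including Maxwell fields, using gravitational sources together with sources for the matter. Their general result \cite[Theorem 2.1]{UW} assumes microlocal linearization stability and the absence of conjugate points (they note that the latter can be removed), and its conclusion concerns the metric alone.

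In this paper we extend the theorem of \cite{LUW} to all globally hyperbolic solutions of the Einstein-Maxwell equations, in all dimensions $n\geq4$. The observer still controls only an electric current. We recover the background electromagnetic field as well as the metric, on a set which contains the closed causal diamond. The linearization stability that we need is proved rather than assumed. We first describe the model and then state the results.

\subsection{The Einstein-Maxwell equations}\label{secmodel}
Fix $n\geq4$ and $\Lambda\in\R$. The equations for a Lorentzian metric $g$ and a closed two form $F$ on a connected $n$-manifold $M$ are
\begin{equation}\label{em}
\begin{gathered}
\ein(g)+\Lambda g=T_{em}+S,\qquad \nabla^aF_{ab}=-J_b,\\
T_{em,ab}=F_{ac}F_b{}^c-\tfrac14F_{cd}F^{cd}g_{ab}.
\end{gathered}
\end{equation}
Here $J$ is the electric current and $S$ is the stress-energy tensor of the apparatus. A \emph{background} is a smooth, time oriented, globally hyperbolic solution $(M,\hg,\hF)$ with $S=0$ and $J=0$. Every solution of \eqref{em} obeys the conservation laws
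\begin{equation}\label{cons}
\nabla_aJ^a=0,\qquad \nabla^aS_{ab}=F_{bc}J^c.
\end{equation}
The second law says that the apparatus must absorb the Lorentz force on the current, so we cannot take $S=0$. The choice made in \cite{LUW} is $S=-\frac12(J^a\phi_a)g$, where $F=d\phi$. The second law then reads $F_{bc}J^c=-\frac12\p_b(J^a\phi_a)$, and this does not follow from the first. To lowest order on Minkowski space, it would prevent a compactly supported current from doing net work, hence from radiating. We therefore change this part of the model, and let the conservation laws determine $S$ in the same way as they determine the charge density.

We write $I^\pm,J^\pm$ for the chronological and causal futures and pasts of $\hg$, and add a subscript for other metrics. Let $\mu:[-1,1]\to M$ be a future directed time-like geodesic, and let $e_1,\dots,e_{n-1}$ be a parallel orthonormal frame of $\dot\mu^\perp$. The Fermi coordinates are
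\[
\Phi(y^0,y')=\exp_{\mu(y^0)}\Big(\sum_{k=1}^{n-1}y^ke_k\Big),\qquad y\in Z=(-1,1)\times D,\quad D=\{|y'|<r\}.
\]
We take $r$ so small that $\Phi$ embeds a neighborhood of $\overline Z$, the field $\p_0$ is time-like there, and each of the discs $\Sigma_\pm=\Phi(\{\pm1\}\times\overline D)$ is space-like and acausal. We put
\[
V=\Phi(Z),\qquad W=I^+(V)\cap I^-(V).
\]
By \cite[Theorems 1.1 and 1.2]{BS}, a compact acausal space-like submanifold with boundary lies in a level set of a Cauchy temporal function. So we may fix such a function $t$ with $\overline V\subset\{t>0\}$ and $\Sigma_+\subset\{t=T_1\}$. Let $M(T)=\{t<T\}$. We fix $T_0>T_1$ so close to $T_1$ that the tube, slightly prolonged in $y^0$, leaves $\{t\leq T_0\}$.

In the prolonged tube consider the vector fields
\[
X_0=\p_0,\qquad X_k=\p_0+c_0(r^2-|y'|^2)\p_k,\quad k=1,\dots,n-1,
\]
where $c_0>0$ is so small that they are time-like. A \emph{control} consists of a symmetric contravariant two tensor $\bar S$ and a vector field $\bar J$, both in $C_c^\infty(V)$. We use the sources
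\begin{equation}\label{law}
J=\bar J+\sigma X_0,\qquad S=\bar S+\sum_{k=0}^{n-1}\rho_kX_k\otimes X_k.
\end{equation}
The functions $\sigma,\rho_k$ vanish initially and are then determined by \eqref{cons}. Thus the recoil is carried by $n$ slow streams which stay in the tube. Like the charge density in \cite{LUW}, and unlike the sources in \cite{KLOU,UW}, they persist until the end of the measurement. The densities $\rho_k$ have no fixed sign. On a vacuum background this is unavoidable, since a conserved tensor satisfying the dominant energy condition cannot arise from zero data \cite[Section 4.3]{HE}.

\subsection{The inverse problem and the main results}
If $g=\hg$ near $\Sigma_-$, let $\Phi_g$ be the Fermi coordinates of $g$ built from the same point, velocity and frame at $\mu(-1)$. A closed form $F$ which equals $\hF$ for $t\leq0$ can be written as $\hF+dA$ by integrating in $t$, whatever the topology of $M$.

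\begin{definition}
An \emph{experiment} is a smooth solution $(g,F=\hF+dA)$ of \eqref{em} on $M(T_0)$, with any sources $S,J$, such that:
\begin{itemize}
\item[(E1)] $(g,A)=(\hg,0)$ outside $J^+(K)$ for some compact $K\subset V$, the level sets of $t$ are space-like for $g$, and $(g,A)$ is in the wave and Lorenz gauge \eqref{gauge};
\item[(E2)] $\Phi_g$ embeds $\overline Z$, and $\Sigma_g=\Phi_g(\{1\}\times\overline D)$ is achronal for $g$;
\item[(E3)] $S$ and $J$ vanish outside $\Phi_g(Z)\cup J_g^+(\Sigma_g)$.
\end{itemize}
Its \emph{data} are the tensors $(\Phi_g^*g,\Phi_g^*F)$ on $Z$. We denote by $\mcd$ the set of data of all experiments.
\end{definition}

The gauge in (E1) is the usual choice of representative for solutions near the background, see \cite[Section 2.3]{LUW}. It is not observed, since the data are taken in Fermi coordinates. The data determine $\Phi_g^*S$ and $\Phi_g^*J$ through \eqref{em}.

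Proposition \ref{exist} below attaches an experiment to each small control. Fix a large integer $N$. Let $\mcd_{em}(\delta)\subset\mcd$ be the set of data of experiments with sources \eqref{law} for which $\bar S=0$ and $\|\bar J\|_{C^N}<\delta$. Similarly, let $\mcd_{gr}(\delta)$ correspond to $\bar J=0$ and $\|\bar S\|_{C^N}<\delta$. We compare two backgrounds with the same $n$, $\Lambda$, $Z$ and $c_0$, and mark their objects with superscripts $(1)$ and $(2)$. Our main result is the following.

\begin{theorem}\label{main1}
Let $(M^{(m)},\hg^{(m)},\hF^{(m)})$, $m=1,2$, be backgrounds of dimension $n\geq4$, with observers as above. Suppose that for some $\delta>0$ we have $\mcd_{em}^{(1)}(\delta)=\mcd_{em}^{(2)}(\delta)$, or merely
\begin{equation}\label{hyp}
\mcd^{(1)}_{em}(\delta)\subset\mcd^{(2)},\qquad \mcd^{(2)}_{em}(\delta)\subset\mcd^{(1)}.
\end{equation}
Then there is a diffeomorphism $\Psi:W^{(1)}\to W^{(2)}$ with $\Psi\circ\Phi^{(1)}=\Phi^{(2)}$ on $Z$ and
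\[
\Psi^*\hg^{(2)}=\hg^{(1)},\qquad \Psi^*\hF^{(2)}=\hF^{(1)}.
\]
\end{theorem}

Condition \eqref{hyp} only says that the response to a small current in either space-time can be imitated by some experiment in the other. The set $W$ contains $J^+(\mu(s_-))\cap J^-(\mu(s_+))$ for $-1<s_-<s_+<1$. It is the natural maximal set, because the response to small controls depends only on the background near $\overline W$. For $n=4$, $\Lambda=0$, $\hF=0$ and simply connected $M$, we obtain \cite[Theorem 1.1]{LUW} with the change of model described above. Note that the metric alone does not determine $\hF$. For example, the polarization angle of a plane electromagnetic wave can be any function of its phase without affecting the metric.

The proof gives two further results.

\begin{theorem}\label{main2}
Theorem \ref{main1} also holds with $\mcd_{gr}$ in place of $\mcd_{em}$.
\end{theorem}

If $\hF=0$, the experiments in $\mcd_{gr}(\delta)$ have $F=0$. So Theorem \ref{main2} includes the inverse problem for $\ein(g)+\Lambda g=S$ on a background which is vacuum everywhere, a case excluded by the non-degeneracy condition of \cite{KLOU}. On such backgrounds one can also avoid measuring the perturbed metric, if the responses to identical controls are compared.

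\begin{theorem}\label{main3}
Let $\hF^{(1)}=0$ and $\hF^{(2)}=0$, and suppose that the two background metrics agree in Fermi coordinates. Suppose that, for each compact $K\subset V$, every sufficiently small control $(0,\bar J)$ supported in $K$ produces the same field $\Phi_g^*F$ in both space-times. Then the conclusion of Theorem \ref{main1} holds.
\end{theorem}

We use the higher order linearization method of \cite{KLU}, with three incoming waves instead of four. Nearly parallel triples of waves and the resulting broken ray transforms come from Chen, Lassas, Oksanen and Paternain \cite{CLOP}. Gaussian beams were used for such problems in \cite{FO}, and WKB solutions for their pairwise interactions in \cite{LLPT}. Our recovery of the conformal class is a variant of the arguments in \cite{KLU} and in Feizmohammadi, Lassas and Oksanen \cite{FLO}. The idea of adapting part of the source to the conservation law is taken from \cite{KLU2,KLOU}, where background scalar fields play the role of our streams.

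The key step is to let two of the three waves become parallel. The leading part of the interaction is then a reflection of the polarization of the remaining wave, so it never vanishes, and no numerical evaluation of symbols is needed. This limit is a classical form of the dominance of graviton exchange in high energy scattering \cite{tH}, and its coefficient comes from Isaacson's effective stress tensor \cite{Is}. Its size gives the conformal factor. The field $\hF$ is then found from the conversion between electromagnetic and gravitational waves along light rays, an effect described by Gertsenshtein \cite{Ge}, see also \cite[Chap.~XI]{Cb}. The nonlinearity is essential to the proof, and we obtain nothing about the inverse problem for the linearized equations.

Section \ref{secwell} treats the direct problem. In Section \ref{seclin} we construct Gaussian beams for the linearized equations. We compute the interaction of three plane waves in Section \ref{secplane} and relate it to the data in Section \ref{secint}. The theorems are proved in Section \ref{secinv}.

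%==================================%
\section{Local well-posedness of the Einstein-Maxwell equations}\label{secwell}

\subsection{Notations}\label{secnot}
We identify vectors and covectors using $\hg$, and write $\xi\cdot\eta$ for their product and $\xi\odot\eta=\xi\otimes\eta+\eta\otimes\xi$. The connection of $\hg$ is $\hn$, and $\square=\hg^{ab}\hn_a\hn_b$. We write $x\ll x'$ if $x'\in I^+(x)$, and $x\leq x'$ if $x'\in J^+(x)$.

We use the following facts about globally hyperbolic manifolds, see \cite[Chaps.~10 and 14]{ON}. The relation $\ll$ is open and $\leq$ is closed. The set $J^+(K)\cap J^-(K')$ is compact if $K,K'$ are, and so is $J^+(K)\cap\{t\leq T\}$. Every point has arbitrarily small causally convex neighborhoods. The interior of $J^+(q)$ is $I^+(q)$, and $\p I^+(q)=J^+(q)\setminus I^+(q)$ is a Lipschitz hypersurface. The end points of a causal curve are chronologically related unless the curve is an unbroken null geodesic, up to parametrization. Also, the cut parameter of a null geodesic, that is, the supremum of those $s$ with $\exp_q(s\eta)\notin I^+(q)$, is lower semicontinuous in $(q,\eta)$; see \cite[Chap.~9]{BEE} and \cite[Section 2.1]{KLU}.

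Since $V$ is open, $J^\pm(V)=I^\pm(V)$. Hence $W$ is causally convex, connected and relatively compact. Since $\Sigma_-$ is achronal, it is disjoint from $J^+(V)$.

\subsection{The reduced Einstein-Maxwell equations}
In this subsection indices are moved with $g$. Put $u=(h,A)$ with $h=g-\hg$, and write $\widetilde S=S-\frac{1}{n-2}(\tr_gS)g$. Equations \eqref{em} are equivalent to $\mce(u)=f$, where
\[
\mce(u)=\Big(-2\ric(g)+2\widetilde T_{em}+\frac{4\Lambda}{n-2}g,\ \nabla^aF_{ab}\Big),\qquad f=(-2\widetilde S_{ab},-J_b).
\]
The wave and Lorenz gauge conditions are
\begin{equation}\label{gauge}
G^a:=g^{bc}(\Gamma^a_{bc}-\widehat\Gamma^a_{bc})=0,\qquad L:=g^{ab}\hn_aA_b=0.
\end{equation}
The reduced operator is $\mcr(u)=\mce(u)+(\nabla_aG_b+\nabla_bG_a,\,dL)$. By the standard formula for the reduced Ricci tensor (see \cite[Lemma 2.1]{Sh}; the computation does not depend on the signature), its two components are
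\begin{align}
\mcr_{ab}={}&g^{cd}\hn_c\hn_dh_{ab}+g^{cd}g^{ef}\Big(\tfrac12\hn_ah_{ec}\hn_bh_{fd}+\hn_ch_{be}\hn_fh_{ad}-\hn_ch_{be}\hn_dh_{af}\label{red1}\\
&-\hn_bh_{ec}\hn_dh_{af}-\hn_ah_{ec}\hn_dh_{bf}\Big)+2F_{ac}F_b{}^c-\frac{F_{cd}F^{cd}}{n-2}g_{ab}+r_{ab}(x,h),\notag\\
\mcr_b={}&g^{cd}\hn_c\hn_dA_b+(\hn_bg^{cd})\hn_cA_d-G^cF_{cb}-F^{cd}\hn_ch_{db}+r_b(x,h,A),\label{red2}
\end{align}
where $r_{ab},r_b$ contain no derivatives of $u$. Every experiment satisfies $\mcr(u)=f$.

Since $\mcr(0)=0$, for a given smooth $u$ we can regard $\mcr(u)$ as a linear wave operator applied to $u$. Its principal part can be taken to be that of $g$ or that of $\hg$. So a solution of $\mcr(u)=f$ with zero initial data is supported in the causal future of $\supp f$, for each of the two metrics.

\subsection{The full Einstein-Maxwell equations}
\begin{prop}\label{exist}
Let $K\subset V$ be compact. Each control supported in $K$ and sufficiently small in $C^N$ gives an experiment with sources of the form \eqref{law}. In Fermi coordinates its sources vanish in a neighborhood of the bottom and the side of $\overline Z$ which depends only on $K$. The zero control gives the background. If the control depends linearly on $\eps\in\R^3$, then $(u,\sigma,\rho)$ is smooth in $(\eps,x)$ for small $\eps$.
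\end{prop}
\begin{proof}
Inserting \eqref{law} in \eqref{cons}, we get
\begin{equation}\label{dust}
\begin{gathered}
X_0\sigma+\sigma\dv_gX_0=-\dv_g\bar J,\\
\sum_k\big((X_k\rho_k)X_k^b+\rho_k\nabla_a(X_k^aX_k^b)\big)=F^b{}_cJ^c-\nabla_a\bar S^{ab}.
\end{gathered}
\end{equation}
The $X_k$ form a basis where $|y'|<r$. There \eqref{dust} is a diagonal system of transport equations: it expresses $X_0\sigma$ and each $X_k\rho_k$ as an affine function of $(\sigma,\rho)$, with coefficients depending on $u$ and $\hn u$. Choose $c>0$ so that $K$ is contained in
\[
K'=\{y^0\geq-1+c,\ \ r^2-|y'|^2\geq c\,e^{-2c_0ry^0},\ \ t\leq T_0\}.
\]
Since $X_k(r^2-|y'|^2)\geq-2c_0r(r^2-|y'|^2)$, no future directed integral curve of an $X_k$ leaves $K'$ before time $T_0$. Outside a neighborhood of $K'$ we extend the $X_k$ to future time-like fields on $M$ and cut off the right hand sides.

Together with $\mcr(u)=f$, this is a quasilinear symmetric hyperbolic system for $(u,\hn u,\sigma,\rho)$. It has the zero solution for the zero control. By finite speed of propagation and the standard stability theory of such systems \cite{Ka,Cb}, for a small control it has a unique smooth solution on $\{t\leq T_0\}$ which vanishes for $t\leq0$. This solution is small in $C^3$ and depends smoothly on parameters. Integration along the $X_k$ and Gronwall's inequality show that $(\sigma,\rho)$ is supported in $K'\cap J^+(K)$. Hence the modifications play no role, \eqref{cons} holds, and $\supp u\subset J^+(K)$.

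The divergence of the Maxwell component of $\mcr(u)=f$ gives $\square_gL=0$, so $L=0$. Thus the Maxwell equations hold, and $T_{em}+S$ is divergence free by \eqref{cons}. The Bianchi identity now gives $\square_gG_a+\ric_a{}^bG_b=0$, so $G=0$. This proves \eqref{em} and (E1).

The map $\Phi_g$ is $C^1$ close to $\Phi$. So it is an embedding, and $\Sigma_g$ is part of a compactly supported, $C^1$ small graph over $\{t=T_1\}$. This gives (E2). The coordinate lines in $K'$ are time-like for $g$, and they stay in $\Phi_g(Z)$, away from its bottom and side, until they cross $\Sigma_g$. This gives (E3) and the assertion on the supports.
\end{proof}

\subsection{Experiments with given data}
Hypothesis \eqref{hyp} provides experiments in the second space-time about which we know only the data. The next two lemmas give the control that we need over them.

\begin{lemma}\label{same}
Under the hypothesis of Theorem \ref{main1} or \ref{main2}, the two backgrounds agree in Fermi coordinates.
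\end{lemma}
\begin{proof}
Some experiment $(g,F)$ on $M^{(2)}$ has the data of the first background. Its sources vanish in $\Phi_g(Z)$, so $u$ is supported in $J_g^+(\Sigma_g)$. This set does not meet $\Phi_g(Z)$, because the coordinate lines are time-like and $\Sigma_g$ is achronal. So $u=0$ on $\Phi_g(Z)$, and consequently $\Phi_g=\Phi^{(2)}$.
\end{proof}

From now on we identify $V^{(1)}$ and $V^{(2)}$ by the Fermi coordinates. We say that a family $v_\eps$ \emph{has an expansion} if, for every $k$, it equals a polynomial in $\eps$ with smooth coefficients up to an error which is $O(|\eps|^k)$ in $C^\infty$ on compact sets.

\begin{lemma}\label{expand}
For each small $\eps\in\R^3$ let $u_\eps$ be an experiment, with no assumption on its dependence on $\eps$. Suppose that the data $(\mathsf g_\eps,\mathsf F_\eps)$ are smooth in $(\eps,y)$ up to $\p Z$ and equal those of the background for $\eps=0$. Suppose also that the sources, in Fermi coordinates, vanish in a fixed neighborhood of the bottom and the side of $\overline Z$.

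Then $u_\eps$ has an expansion on $M(T_1)$ and $\Phi_{g_\eps}$ has an expansion on $[-1,1)\times\overline D$, with constant terms $0$ and $\Phi$. Each seminorm of a coefficient is bounded by a polynomial in finitely many seminorms of the Taylor coefficients of the data.
\end{lemma}
\begin{proof}
We omit the subscript $\eps$. Since $\Phi_g$ is an isometry from $\mathsf g$ to $g$,
\begin{equation}\label{isom}
\p_a\p_b\Phi_g^c=\Gamma^d_{ab}(\mathsf g)\,\p_d\Phi_g^c-\big(\Gamma^c_{de}(g)\circ\Phi_g\big)\,\p_a\Phi_g^d\,\p_b\Phi_g^e.
\end{equation}
For $a=0$ this is an ordinary differential equation for $(\Phi_g,d\Phi_g)$ along the coordinate lines. Its initial values on the bottom of $Z$ are those of $\Phi$.

Fix $T<T_1$ and a large integer $s$. Let $E_s(t)$ be the sum of the $L^2$ norms of $\hn^ju$, $j\leq s+1$, on the slice at time $t$. For a small $\theta>0$, let $t_1\leq T$ be maximal with $E_s\leq\theta$ on $[0,t_1]$. The coordinate lines of $\Phi_g$ are future time-like for $g$, so their parts in $\{t\leq t_1\}$ are initial segments. On these segments, \eqref{isom} and Sobolev's inequality show that $(\Phi_g,d\Phi_g)$ is within $O(\theta+|\eps|)$ of $(\Phi,d\Phi)$. For small $\theta$ and $\eps$ it follows that $\Sigma_g\subset\{t>t_1\}$. By (E3), the sources in $\{t\leq t_1\}$ are therefore the push-forwards of the sources in Fermi coordinates. The latter are $O(|\eps|)$ in $C^\infty$.

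The inverse $y=\Phi_g^{-1}$ satisfies \eqref{isom} with $g$ and $\mathsf g$ interchanged. By differentiating that equation, we see that the $j$-th derivatives of $dy$ and $(dy)^{-1}$ are polynomials in derivatives of $u$, of total order at most $j$ and with bounded coefficients. Hence the $L^2$ norms of $\hn^jf$, $j\leq s$, on slices up to time $t_1$ are $O(|\eps|)$. The energy estimate for $\mcr(u)=f$ gives $E_s\leq C|\eps|$ on $[0,t_1]$, so $t_1=T$ for small $\eps$. As $s$ and $T$ are arbitrary, $u=O(|\eps|)$ in $C^\infty(M(T_1))$. By \eqref{isom}, also $\Phi_g-\Phi=O(|\eps|)$ in $C^\infty$.

Suppose that $u$ and $\Phi_g$ are polynomials in $\eps$ modulo $O(|\eps|^k)$, and let $P=\mcr'(0)$. Since $u$ and the sources in Fermi coordinates vanish at $\eps=0$, the right hand side of
\[
Pu=f-(\mcr(u)-Pu)
\]
is a polynomial modulo $O(|\eps|^{k+1})$. By the linear energy estimate so is $u$, and by \eqref{isom} so is $\Phi_g$. This proves the expansions. It also shows that the coefficients are obtained by solving successively linear equations with fixed coefficients and polynomial right hand sides, which gives the bounds.
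\end{proof}

%==================================%
\section{Linearization of the Einstein-Maxwell equations}\label{seclin}

\subsection{Polarizations}
The linearized operator has the form $P=\square+B^c\hn_c+B_0$. We call an element $a=(h,\alpha)$ of the fiber in which $u$ takes values an \emph{amplitude}. Put $B(\xi)=B^c\xi_c$, $\beta=\hF(\xi,\cdot)$ and $\nu=h(\xi,\cdot)-\frac12(\tr h)\xi$. From \eqref{red1} and \eqref{red2} we read off
\begin{equation}\label{Bxi}
B(\xi)(h,\alpha)=\Big(2\beta\odot\alpha-\frac{4\,\beta\cdot\alpha}{n-2}\,\hg+2\xi\odot\hF(\cdot,\alpha),\ -h(\beta,\cdot)-\hF(\nu,\cdot)\Big).
\end{equation}
On amplitudes we use the non-degenerate bilinear form
\[
\langle(h,\alpha),(h',\alpha')\rangle=\tfrac14\big(h_{ab}h'^{ab}-\tfrac12\tr h\,\tr h'\big)+\alpha\cdot\alpha'.
\]
For a null covector $\xi\neq0$, the amplitudes satisfying the gauge conditions and the pure gauge amplitudes are
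\[
\mcg_\xi=\{(h,\alpha):h(\xi,\cdot)=\tfrac12(\tr h)\xi,\ \alpha\cdot\xi=0\},\qquad \mck_\xi=\{(\xi\odot\omega,c\,\xi)\},
\]
where $\omega$ is any covector and $c$ any scalar. We have $\mck_\xi\subset\mcg_\xi=\mck_\xi^\perp$. The space of \emph{polarizations} is $\mcp_\xi=\mcg_\xi/\mck_\xi$. It depends only on the line spanned by $\xi$.

Let $\ell$ be a null covector not parallel to $\xi$. Each polarization has a unique representative annihilated by $\ell$. By the gauge conditions this representative is trace free and is also annihilated by $\xi$. We call it the representative on $\{\xi,\ell\}^\perp$. It follows that restriction to $\xi^\perp$ gives an isomorphism
\[
\mcp_\xi\simeq S_0^2E_\xi\oplus E_\xi,\qquad E_\xi=\xi^\perp/\R\xi,
\]
where $S^2_0$ denotes trace free symmetric tensors, and that $\langle\cdot,\cdot\rangle$ is positive definite on $\mcp_\xi$. Polarizations in the first summand are called \emph{gravitational}, and those in the second \emph{electromagnetic}.

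Using $\beta\cdot\xi=0$ in \eqref{Bxi}, one checks that $B(\xi)$ preserves $\mcg_\xi$ and $\mck_\xi$. The induced map on $\mcp_\xi$ is
\begin{equation}\label{mix}
\mcb(\xi)(h,\alpha)=\Big(2\beta\odot\alpha-\frac{4\,\beta\cdot\alpha}{n-2}\Id,\ -h(\beta,\cdot)\Big),
\end{equation}
with $\beta$ now regarded as an element of $E_\xi$. This map sends each summand into the other. It is skew, since $\langle\mcb(\xi)(h,\alpha),(h,\alpha)\rangle=h(\beta,\alpha)-h(\beta,\alpha)=0$. So along a null geodesic with parallel tangent $\xi$, the equation
\begin{equation}\label{transp}
2\hn_\xi p+\mcb(\xi)p=0
\end{equation}
defines isometries $\Pi_{x\to x'}$ between the polarization spaces. They do not change if $\xi$ is multiplied by a nonzero real constant.

Let $P^*$ be the transpose of $P$ with respect to $\int\langle\cdot,\cdot\rangle\,dV_{\hg}$. Its first order part is $-B(\xi)^*$. This map also preserves $\mcg_\xi=\mck_\xi^\perp$ and $\mck_\xi=\mcg_\xi^\perp$, and it induces $-\mcb(\xi)^*=\mcb(\xi)$. Thus $P$ and $P^*$ lead to the same equation \eqref{transp}.

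\subsection{Gaussian beams}
We consider families depending on a large parameter $\tau$. A family is \emph{tempered} if each of its $C^\infty$ seminorms grows at most polynomially. It is \emph{negligible} on an open set if it is $O(\tau^{-\infty})$ in $C^\infty$ on compact subsets. We write $\equiv$ for equality modulo negligible terms. A \emph{symbol} of order $k$ has an asymptotic series $\sum_{j\geq0}\tau^{k-j}b_j(x)$ with smooth coefficients.

Let $\gamma$ be a null geodesic with parallel tangent covector $\xi$, of either time orientation. Its part in $\{0\leq t\leq T_0\}$ is compact and embedded. By the Gaussian beam construction \cite{Ra}, which allows conjugate points, there is a complex function $\phi$ near this part such that
\[
\phi=0\ \text{ and }\ d\phi=\xi\ \text{ on }\gamma,\qquad \operatorname{Im}\phi\geq c\operatorname{dist}(\cdot,\gamma)^2,\quad c>0,
\]
and $d\phi\cdot d\phi$ vanishes to infinite order on $\gamma$. Its Taylor series along $\gamma$ solves ordinary differential equations, and such a phase given near one point of $\gamma$ extends along $\gamma$ with a unique Taylor series. Let $w$ be a nowhere vanishing solution of
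\begin{equation}\label{scalar}
2\hn_\xi w+(\square\phi)w=0\quad\text{on }\gamma.
\end{equation}
The \emph{linearized source} of a control is $f=(-2\widetilde S,-J)$, where $S,J$ are given by \eqref{law} and \eqref{dust} with $(g,F)=(\hg,\hF)$.

\begin{lemma}\label{beam}
Let $x\in\gamma\cap V$, let $p$ be a polarization at $x$, and let $U\subset V$ be a small ball about $x$. There is a complex control $\tau e^{\ii\tau\phi}(s,j)$, with $s,j\in C_c^\infty(U)$, which has the following properties.
\begin{enumerate}
\item $s=0$ if $p$ is electromagnetic, and $j=0$ if $p$ is gravitational.
\item The linearized source satisfies $f\equiv e^{\ii\tau\phi}b'$ with a symbol $b'$ of order one supported in $U$.
\item The retarded solution of $Pv=f$ satisfies $v\equiv e^{\ii\tau\phi}b$ with a symbol $b$ of order zero, and it is negligible near the part of $\gamma$ before $U$. On the part after $U$, the leading coefficient of $b$ is $wa$, where $a\in\mcg_\xi$ represents the transport $\Pi p'$ of a polarization $p'$ at $x$. As $U$ shrinks to $x$, $p'\to p$.
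\end{enumerate}
The same holds for the advanced solution of $P^*v=f$, with ``before'' and ``after'' interchanged.
\end{lemma}
\begin{proof}
Take a trace free representative $(h,\alpha)$ of $p$ annihilated by $\xi$, and extend it along $\gamma$ by parallel translation. Choose $(s,j)=-\ii w\vartheta\,(\frac12h,\alpha)$ on $\gamma$, where $\vartheta$ is a real bump function of one sign supported in $U$, and extend it off $\gamma$ so that (1) holds.

We have $X_k\phi\neq0$ in $U$, because $X_k$ is time-like and $\xi$ is null. So the linear system \eqref{dust} can be solved to all orders in $\tau$ by repeated division by $X_k\phi$. The result is $e^{\ii\tau\phi}$ times symbols of order one supported in $U$, and the exact solution differs from it by a negligible term. The leading coefficients vanish on $\gamma$, since $j\cdot\xi=0$ and $s(\xi,\cdot)=0$ there. This proves (2), and shows that the leading coefficient of $b'$ on $\gamma$ is $\ii w\vartheta(h,\alpha)$.

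Modulo a negligible term we have
\[
P(e^{\ii\tau\phi}b)\equiv e^{\ii\tau\phi}\Big(\ii\tau\big(2\hn_{d\phi}+\square\phi+B(d\phi)\big)b+Pb\Big).
\]
We solve the resulting transport equations to infinite order on $\gamma$, with zero data before $U$, and sum by Borel's lemma. By the energy estimate, the exact solution differs from $e^{\ii\tau\phi}b$ by a negligible term. The leading coefficient is $wa$, where
\[
2\hn_\xi a+B(\xi)a=\vartheta(h,\alpha)\quad\text{on }\gamma.
\]
Hence $a\in\mcg_\xi$, and its class solves \eqref{transp} outside $U$. We normalize the integral of $\vartheta$ in the affine parameter to be $2$ or $-2$, according to the direction of integration. Then $p'\to p$ by Duhamel's formula. The proof for $P^*$ is the same.
\end{proof}

%==================================%
\section{Interactions of plane waves}\label{secplane}
In this section the background is Minkowski space, with $\hF=0$ and $\Lambda=0$. Then every term of $\mcr(u)$ contains exactly two derivatives. Let $\xi_0,\dots,\xi_3$ be nonzero null covectors with sum zero, such that $\xi_1,\xi_2,\xi_3$ are pairwise non-parallel. For nonempty $I\subset\{1,2,3\}$ put $\xi_I=\sum_{i\in I}\xi_i$ and $\eps^I=\prod_{i\in I}\eps_i$. Note that $\xi_{ij}\cdot\xi_{ij}=2\xi_i\cdot\xi_j\neq0$.

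We compute modulo $\eps_1^2,\eps_2^2,\eps_3^2$ with complex fields of the form
\[
u=\sum_I\eps^Ia_Ie^{\ii\xi_I\cdot x},\qquad a_I=(h_I,\alpha_I).
\]
A subscript $I$ denotes the coefficient of $\eps^Ie^{\ii\xi_I\cdot x}$. Given $a_i\in\mcg_{\xi_i}$, $i=1,2,3$, the equations $\mcr(u)_{ij}=0$ determine the $a_{ij}$. As $\xi_{123}=-\xi_0$ is null, the amplitude
\[
\mca(a_1,a_2,a_3)=\mcr(u)_{123}
\]
does not depend on $a_{123}$.

\begin{lemma}\label{ward}
We have $\mca(a_1,a_2,a_3)\in\mcg_{\xi_0}$, and its class in $\mcp_{\xi_0}$ depends only on the classes of $a_1,a_2,a_3$.
\end{lemma}
\begin{proof}
The laws \eqref{cons} hold identically for the sources defined by $\mce(u)$. So if $\mce(u)_{I'}=0$ for all $I'\subsetneq I$, then $\mce(u)_I=(k,b)$ satisfies
\begin{equation}\label{bianchi}
k(\xi_I,\cdot)=\tfrac12(\tr k)\xi_I,\qquad b\cdot\xi_I=0.
\end{equation}
Since $a_i\in\mcg_{\xi_i}$, the first order coefficients of $G$, $L$ and $\mce(u)$ vanish. For $|I|=2$ we then have $\mce(u)_I=-\ii(\xi_I\odot G_I,L_I\xi_I)$, and \eqref{bianchi} gives $(\xi_I\cdot\xi_I)(G_I,L_I)=0$. So $G$, $L$ and $\mce(u)$ vanish through second order. Now \eqref{bianchi} shows that $\mce(u)_{123}\in\mcg_{\xi_0}$, and by the definition of $\mcr$ we have $\mca-\mce(u)_{123}\in\mck_{\xi_0}$.

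Next, pull back $(g,A)$ by the formal diffeomorphism $x\mapsto x+\sum_{|I|\leq2}\eps^I\omega_Ie^{\ii\xi_I\cdot x}$, and add the differential of $\sum_{|I|\leq2}\eps^Ic_Ie^{\ii\xi_I\cdot x}$ to $A$. This does not change $\mce(u)$, which is covariant and vanishes through second order. By the choice of $\omega_i,c_i$ we can add any element of $\mck_{\xi_i}$ to $a_i$. For $|I|=2$, the parameters $\omega_I,c_I$ contribute $-(\xi_I\cdot\xi_I)(\omega_I,c_I)$ to $(G_I,L_I)$, so they can be chosen to restore $G_I=0$ and $L_I=0$. The new field then satisfies $\mcr(u)_{ij}=0$. It is therefore the field attached to the new amplitudes, and the second assertion follows.
\end{proof}

By the lemma, for $p_i\in\mcp_{\xi_i}$ we may define
\[
\mcm(p_0,p_1,p_2,p_3)=\langle a_0,\mca(a_1,a_2,a_3)\rangle
\]
using any representatives $a_i$. We compute this quantity in a limit.

Let $\xi,\eta,\ell$ be pairwise non-parallel future null covectors. For large $\la$ set
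\begin{equation}\label{config}
\begin{gathered}
\xi_0=-\kappa\eta,\qquad\xi_1=\xi,\qquad\xi_2=\la\ell,\qquad\xi_3=-\la\ell-\zeta,\\
\zeta=\xi-\kappa\eta,\qquad\kappa=\frac{\la\,\xi\cdot\ell}{\la\,\eta\cdot\ell+\xi\cdot\eta}.
\end{gathered}
\end{equation}
The sum of the $\xi_i$ is zero, and the choice of $\kappa$ makes $\xi_3$ null. As $\la\to\infty$, the number $\kappa$ tends to $\xi\cdot\ell/\eta\cdot\ell>0$. So $\zeta$ stays bounded, $\zeta\cdot\zeta=-2\kappa\,\xi\cdot\eta$ has a nonzero limit, and the line spanned by $\xi_3$ tends to that of $\ell$.

We identify both $E_\xi$ and $E_\eta$ with the Euclidean space $E=\{\xi,\eta\}^\perp$. Let $e$ be the orthogonal projection of $\ell$ to $E$. Since $\ell$ is null,
\begin{equation}\label{norme}
|e|^2=-\frac{2(\xi\cdot\ell)(\eta\cdot\ell)}{\xi\cdot\eta}>0.
\end{equation}
The reflection $v\mapsto v-2(v\cdot e)e/|e|^2$ of $E$ acts on $S_0^2E\oplus E$. This gives an isometry $R_e:\mcp_\xi\to\mcp_\eta$.

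\begin{prop}\label{limit}
Let $p_0\in\mcp_\eta$, $p_1\in\mcp_\xi$, $p_2\in\mcp_\ell$, and let $p_3(\la)\in\mcp_{\xi_3}$ tend to $p_2$. Then
\[
\lim_{\la\to\infty}\la^{-2}\mcm(p_0,p_1,p_2,p_3(\la))=|e|^2\,\langle p_2,p_2\rangle\,\langle p_0,R_ep_1\rangle.
\]
\end{prop}
\begin{proof}
Take the representatives $a_0$ on $\{\eta,\ell\}^\perp$, $a_1$ and $a_2$ on $\{\xi,\ell\}^\perp$, and $a_3$ on $\{\xi,\xi_3\}^\perp$. They are bounded, and $a_3\to a_2$. The covector $\xi_2$ annihilates $a_0,a_1,a_2$, the covector $\xi_3$ annihilates $a_3$, and $\xi_2+\xi_3=-\zeta$ is bounded. So the contraction of any of $\xi_1,\xi_2,\xi_3$ with any $a_i$ is bounded. The product $\xi_2\cdot\xi_3=\frac12\zeta\cdot\zeta$ is also bounded. The only unbounded contractions are
\begin{equation}\label{large}
\xi_1\cdot\xi_2=\la\,\xi\cdot\ell,\qquad\xi_1\cdot\xi_3=-\la\,\xi\cdot\ell+O(1).
\end{equation}

By \eqref{red1} and \eqref{red2}, $\mcm$ is a linear combination, with constant coefficients, of two kinds of terms. The cubic part of $\mcr$ gives complete contractions of $a_0,\dots,a_3$ with two covectors from $\{\xi_1,\xi_2,\xi_3\}$. These are $O(\la)$. The terms which involve $a_{ij}$ are complete contractions with four covectors, divided by $2\xi_i\cdot\xi_j$. The numerators are $O(\la^2)$, so by \eqref{large} the terms with $a_{12}$ and $a_{13}$ are $O(\la)$.

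A term with $a_{23}$ is $O(\la)$ unless its numerator contains two factors from \eqref{large}. Then $\xi_1$ must occur twice, that is, both derivatives in the outer quadratic term must fall on the first wave. This happens only in $g^{cd}\p_c\p_du$, which contributes $h_{23}(\xi,\xi)a_1$. Moreover, both covectors in the numerator of $h_{23}$ must carry its free indices. The quadratic terms of \eqref{red1} in which both derivatives carry the free indices are
\[
\tfrac12\p_ah_{cd}\,\p_bh^{cd}+2\p_aA_c\,\p_bA^c.
\]
Their contribution to $h_{23}$ is $-2\langle a_2,a_3\rangle\,\xi_2\odot\xi_3/(\zeta\cdot\zeta)$. We conclude that
\[
\mcm=\frac{4\la^2(\xi\cdot\ell)^2}{\zeta\cdot\zeta}\,\langle a_2,a_3\rangle\,\langle a_0,a_1\rangle+O(\la).
\]
By \eqref{norme}, $4(\xi\cdot\ell)^2/(\zeta\cdot\zeta)\to|e|^2$.

It remains to compute $\langle a_0,a_1\rangle$. For $v,v'\in E$, the representatives on $\{\xi,\ell\}^\perp$ and on $\{\eta,\ell\}^\perp$ have the product
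\[
\Big(v-\frac{v\cdot e}{\xi\cdot\ell}\,\xi\Big)\cdot\Big(v'-\frac{v'\cdot e}{\eta\cdot\ell}\,\eta\Big)=v\cdot v'-\frac{2(v\cdot e)(v'\cdot e)}{|e|^2},
\]
again by \eqref{norme}. Applying this to each index gives $\langle a_0,a_1\rangle=\langle p_0,R_ep_1\rangle$.
\end{proof}

%==================================%
\section{Interactions of Gaussian beams}\label{secint}
We now assume the hypothesis of Theorem \ref{main1} or that of Theorem \ref{main2}. A polarization is called \emph{admissible} if it is electromagnetic in the first case, and if it is gravitational in the second.

A \emph{ray} is a null geodesic which starts at a point of $V$ and is extended maximally in one time direction. Since the two metrics agree on $V$, the same initial data define rays $\gamma^{(m)}$ in both manifolds. Consider future rays $\gamma_1,\gamma_2,\gamma_3$, and a past ray $\gamma_0$ starting at $z\in V$. Each carries a parallel tangent covector $\xi_i$, of either time orientation. We assume:
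\begin{itemize}
\item[(R)] For $m=1,2$, the rays $\gamma_1^{(m)},\gamma_2^{(m)},\gamma_3^{(m)}$ lie on three different geodesics, and none of them passes through $z$.
\end{itemize}
Two different null geodesics have only finitely many common points in a compact set. So for $i=0,\dots,3$ we can choose a small ball $U_i\subset V$, centered at an interior point of $\gamma_i$ as close as we like to its initial point, such that $\overline U_i$ misses $\gamma_j^{(m)}$ for $j\in\{1,2,3\}\setminus\{i\}$ and $m=1,2$.

Choose phases $\phi_i$ and functions $w_i$ which are the same in both manifolds near the initial points. Apply Lemma \ref{beam} in $U_1,U_2,U_3$ with admissible polarizations, and in $U_0$, for $P^*$, with any polarization. We obtain linearized sources $f_i$, which we take to be supported in $U_i$ after dropping negligible terms, and beams $v_i^{(m)}$. The source $f_0$ is not used in any experiment. It serves only as a test function for the data.

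In each manifold let $v_{ij}$ and $v_{123}$ be the retarded solutions of
\begin{equation}\label{higher}
\begin{split}
Pv_{ij}&=-\mcr''(v_i,v_j),\\
Pv_{123}&=-\mcr'''(v_1,v_2,v_3)-\mcr''(v_{12},v_3)-\mcr''(v_{13},v_2)-\mcr''(v_{23},v_1),
\end{split}
\end{equation}
where the derivatives of $\mcr$ are taken at $u=0$. The first right hand side is, modulo a negligible term, $e^{\ii\tau(\phi_i+\phi_j)}$ times a symbol of order two. It is negligible off $\gamma_i\cap\gamma_j$, and at the points of this set $d\phi_i+d\phi_j$ is not null. By repeated division and the energy estimate,
\begin{equation}\label{second}
v_{ij}\equiv e^{\ii\tau(\phi_i+\phi_j)}b_{ij},
\end{equation}
where $b_{ij}$ is a symbol of order zero supported near $\gamma_i\cap\gamma_j$. In particular $v_{ij}$ is negligible off this set. The same is true if some beams are replaced by their complex conjugates. Define
\[
\mci^{(m)}(\tau)=\int\langle f_0,v_{123}^{(m)}\rangle\,dV_{\hg}.
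\]

\begin{lemma}\label{compare}
We have $\mci^{(1)}(\tau)-\mci^{(2)}(\tau)=O(\tau^{-\infty})$.
\end{lemma}
\begin{proof}
By trilinearity we may replace each of the three controls by its real or imaginary part $c_i$. For fixed $\tau$, Proposition \ref{exist} gives experiments $u^{(1)}_\eps$ with controls $\sum\eps_ic_i$. By the hypothesis, for small $\eps$ there are experiments $u^{(2)}_\eps$ with the same data, and Lemma \ref{expand} applies to them. The map
\[
\chi_\eps=\Phi_{g^{(1)}_\eps}\circ\Phi_{g^{(2)}_\eps}^{-1}
\]
pulls back $(g,F,S,J)^{(1)}$ to $(g,F,S,J)^{(2)}$. It has an expansion on $V$ whose constant term is the identity. We denote the coefficient of $\eps^I$ by a subscript $I$. All such coefficients are tempered in $\tau$. Let $\Gamma_I$ be the union of the sets $\gamma_i^{(m)}\cap V$ with $i\in I$ and $m=1,2$. We prove the following by induction on $|I|$.
\begin{itemize}
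\item[(a)] In both manifolds, for $t<T_1$, the coefficients of order $I$ of the sources are negligible if $|I|\geq2$, and are the linearized sources of $c_i$ if $I=\{i\}$. Consequently $u_I^{(m)}\equiv v_I^{(m)}$.
\item[(b)] If $|I|\leq2$, then $\chi_I$ is negligible on $V\setminus\Gamma_I$.
\end{itemize}

For $|I|=1$, (a) holds because the sources vanish at $\eps=0$. Let $|I|\geq2$. In $M^{(1)}$ the coefficient $(\sigma,\rho)_I$ solves the linear transport system obtained by differentiating \eqref{dust}. Each term on its right hand side contains a coefficient of order $I'$ of the control or of $(\sigma,\rho)$, and a coefficient $u_{I''}$, possibly differentiated. Here $I',I''$ are disjoint nonempty subsets of $I$. If $|I'|\geq2$, the first factor is negligible by induction. If $I'=\{k\}$, it is negligible off $\overline U_k$, while the second factor is negligible near $\overline U_k$ because $k\notin I''$. So $(\sigma,\rho)_I$ is negligible. The additional terms which arise from pulling back the sources by $\chi_\eps$, or from lowering indices, have the same form, with $\chi_{I''}$ or $u^{(m)}_{I''}$ as the second factor. This proves the first part of (a). The second part follows by comparing the coefficients of $\mcr(u)=f$ with \eqref{higher}.

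To prove (b), note that the isometry $\chi_\eps$ satisfies \eqref{isom} with the metrics $g^{(2)}_\eps$ and $g^{(1)}_\eps$. So along any curve in $V$, the pair $(\chi_I,d\chi_I)$ solves a linear ordinary differential equation whose coefficients do not depend on $\tau$. Each forcing term contains some $u^{(m)}_{I'}$ with $I'\subset I$ or some $\chi_{I'}$ with $I'\subsetneq I$. Hence it is negligible off $\Gamma_I$. Near $\Sigma_-$ the coefficients of $u^{(m)}_\eps$ vanish by finite speed of propagation, and so does $\chi_I$. The set $V\setminus\Gamma_I$ is connected, since $\Gamma_I$ is a finite union of closed one-dimensional submanifolds with boundary. This proves (b).

Near $\overline U_0$ all $u_I^{(m)}$ and $\chi_I$ with $|I|\leq2$ are thus negligible. With $Y=\chi_{123}$ we get there
\[
h^{(2)}_{123}-h^{(1)}_{123}\equiv\mcl_Y\hg,\qquad d\big(A^{(2)}_{123}-A^{(1)}_{123}\big)\equiv\mcl_Y\hF=d\big(\hF(Y,\cdot)\big).
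\]
By the homotopy formula on a ball, $v^{(2)}_{123}-v^{(1)}_{123}\equiv(\mcl_Y\hg,\hF(Y,\cdot)+d\theta)$ with a tempered function $\theta$. Write $f_0=(-2\widetilde S,-J)$. Then $\langle f_0,(h,A)\rangle=-\frac12S^{ab}h_{ab}-J^aA_a$, and integration by parts gives
\[
\mci^{(2)}-\mci^{(1)}\equiv\int\Big(Y^b\big(\hn^aS_{ab}-\hF_{bc}J^c\big)+\theta\,\hn_aJ^a\Big)dV_{\hg}.
\]
This is negligible, because $S,J$ satisfy the linearized conservation laws up to negligible errors.
\end{proof}

\begin{prop}\label{detect}
Assume {\rm(R)}. Suppose that the four rays have exactly one common point $q$ in $M^{(1)}$, that it is none of their initial points, and that $\sum_{i=0}^3\xi_i=0$ at $q$. Let $p_0,\dots,p_3$ be polarizations at the initial points, with $p_1,p_2,p_3$ admissible. Let $\mcm^{(1)}$ be the value of $\mcm$ on their transports to $q$.
\begin{enumerate}
\item If $\mcm^{(1)}\neq0$, then the four rays have a common point in $M^{(2)}$.
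\item Suppose that $\Psi:W^{(1)}\to W^{(2)}$ is a diffeomorphism with $\Psi|_V=\Id$ and $\Psi^*\hg^{(2)}=\Omega^2\hg^{(1)}$, $\Omega>0$. Then $\mcm^{(1)}=\Omega(q)^{4-n}\mcm^{(2)}$, where $\mcm^{(2)}$ is defined in the same way at $\Psi(q)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Theta=\sum_{i=0}^3\phi_i$. By Green's formula, \eqref{higher} and \eqref{second}, in each manifold
\[
\mci=\int\langle v_0,Pv_{123}\rangle\,dV_{\hg}\equiv\tau^2\int e^{\ii\tau\Theta}\,b\,dV_{\hg},
\]
where $b$ is a compactly supported symbol of order zero. We have $\operatorname{Im}\Theta>0$ except at common points of the rays. If there is no common point, $\mci$ is negligible.

At $q$ we have $\Theta=0$ and $d\Theta=0$. The Hessian of $\operatorname{Im}\Theta$ is positive definite, since the rays are not all tangent. Only the terms of $\mcr$ with two derivatives contribute to the leading coefficients of $b_{ij}$ and $b$. In an orthonormal frame at $q$ these are the terms considered in Section \ref{secplane}. So the stationary phase formula \cite[Theorem 7.7.5]{Ho} gives
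\begin{equation}\label{stat}
\mci=\tau^{2-n/2}\big(C\mcm'+O(\tau^{-1})\big),\qquad C=-\frac{(2\pi)^{n/2}|\det\hg(q)|^{1/2}}{\det(\Theta''(q)/\ii)^{1/2}}\prod_{i=0}^3w_i(q)\neq0.
\end{equation}
Here $\mcm'$ is the value of $\mcm$ on the polarizations of the four beams at $q$. By Lemma \ref{beam}, it tends to $\mcm^{(1)}$ as the balls $U_i$ shrink to the initial points, while $C$ does not depend on the balls. Together with Lemma \ref{compare} this proves (1).

In case (2), $\Psi$ maps the parts of the rays in $W^{(1)}$, with their covectors, to those in $W^{(2)}$. All common points lie in these sets, so $\Psi(q)$ is the only one in $M^{(2)}$, and \eqref{stat} holds there too. Identify the two sets by $\Psi$. The eikonal equation is conformally invariant, so the phases have the same Taylor series. From
\[
\square_{\Omega^2\hg}\phi=\Omega^{-2}\big(\square\phi+(n-2)\,d\log\Omega\cdot d\phi\big),
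\]
equation \eqref{scalar} and $\Omega|_V=1$, we get $w_i^{(2)}=\Omega^{1-n/2}w_i^{(1)}$. The volume density is multiplied by $\Omega^n$. So $C^{(2)}=\Omega(q)^{4-n}C^{(1)}$, and (2) follows from Lemma \ref{compare} by shrinking the balls.
\end{proof}

%==================================%
\section{Determination of the space-time}\label{secinv}

\subsection{Earliest observations}
For $q\in W$, let $\mco^+(q)$ be the set of points $z=\exp_q(s\eta)\in V$ such that $\eta$ is future null and $s>0$ is smaller than the cut parameter. The facts in Section \ref{secnot} give:
\begin{itemize}
\item[(O1)] The segment from $q$ to $z\in\mco^+(q)$ provides the only causal curve from $q$ to any of its points.
\item[(O2)] If $\exp_q(s\eta)\in\mco^+(q)$ as above, then $\exp_{q'}(s\eta')\in\mco^+(q')$ for null $(q',\eta')$ near $(q,\eta)$.
\item[(O3)] $\mco^+(q)$ is nonempty and dense in the hypersurface $V\cap\p I^+(q)$.
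\end{itemize}
To see (O3), note that the connected set $V\setminus\{q\}$ meets both $I^+(q)$ and $I^-(q)$, so it meets $\p I^+(q)$. Moving such a point slightly back along a null geodesic from $q$ gives a point of $\mco^+(q)$. The set $\mco^+(q)$ stays dense after finitely many null geodesics are removed from it. We define $\mco^-(q)$ by reversing time.

\begin{lemma}\label{inj}
If $q\in W$, $q'\in M$ and $I^+(q)\cap V=I^+(q')\cap V$, then $q=q'$.
\end{lemma}
\begin{proof}
Take $z_1,z_2\in\mco^+(q)\setminus\{q'\}$ on different null geodesics $c_1,c_2$ through $q$. Since $z_j\in\p I^+(q')$, there is a null geodesic from $q'$ to $z_j$. It is part of $c_j$, because $c_j$ stays outside $I^+(q')$ slightly beyond $z_j$. So $q'$ lies on both $c_1$ and $c_2$, before $z_1$. Suppose that $q\neq q'$. Go from the earlier of the two points to the later along $c_2$, and then to $z_1$ along $c_1$. This curve is broken, so $z_1\in I^+(q)\cup I^+(q')$, a contradiction.
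\end{proof}

Every point of $V$ has arbitrarily small neighborhoods $\mcu\subset V$ which are causally convex in both manifolds. Indeed, take one for $M^{(2)}$ inside one for $M^{(1)}$ which lies in $V$. A \emph{pair} consists of two future rays $\gamma_1,\gamma_2$ with initial points $x_1,x_2$ in such a set $\mcu$, such that $x_1\notin\gamma_2$ and $x_2\notin\gamma_1$. A ray which leaves $\mcu$ does not return. So this condition means the same in both manifolds, and it implies that the two rays lie on different geodesics.

Every $q\in W$ is the first meeting point of a pair. In fact, let $\gamma_1$ be the ray from any $x_1\in\mco^-(q)$ through $q$. Any other null geodesic through $q$ with a nearby direction contains a ray $\gamma_2$ starting near $x_1$. By (O1) with time reversed, the two rays form a pair and do not meet before $q$.

\begin{prop}\label{broken}
Let $\gamma_1,\gamma_2$ be a pair whose first meeting point in $M^{(1)}$ is $q\in W^{(1)}$. Let $z\in\mco^+(q)$ lie on none of the rays $\gamma_1^{(m)},\gamma_2^{(m)}$, and let $\gamma_0$ be the past ray from $z$ through $q$. Let $\xi,\ell,\eta$ be future tangent covectors of $\gamma_1,\gamma_2,\gamma_0$ at $q$, and define $e$ as in Section \ref{secplane}.
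\begin{enumerate}
\item The rays $\gamma_0^{(2)},\gamma_1^{(2)},\gamma_2^{(2)}$ have a common point.
\item If $\Psi$ is as in Proposition \ref{detect}(2), then for every admissible polarization $p$ at $x_1$,
\begin{equation}\label{brt}
\Pi^{(1)}_{q\to z}\,R_e\,\Pi^{(1)}_{x_1\to q}\,p=\Omega(q)^{2-n}\,\Pi^{(2)}_{\Psi(q)\to z}\,R_e\,\Pi^{(2)}_{x_1\to\Psi(q)}\,p.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
The covectors $\xi,\ell,\eta$ are pairwise non-parallel. Define $\xi_0,\dots,\xi_3$ at $q$ by \eqref{config}. For large $\la$, the geodesic through $q$ tangent to $\xi_3$ contains a future ray $\gamma_3$ whose initial point and direction tend to those of $\gamma_2$. Then $\gamma_3^{(m)}$ misses $z$ for $m=1,2$. The three future rays start in $\mcu$ and lie on different geodesics in $M^{(1)}$, hence also in $M^{(2)}$. So (R) holds.

The four rays have no common point in $M^{(1)}$ before $q$, by the choice of $q$. They have none after $q$, by (O1). Thus Proposition \ref{detect} applies. Take admissible $p_1=p\neq0$ and $p_2\neq0$, and admissible $p_3(\la)\to p_2$. Since transport is isometric, Proposition \ref{limit} gives
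\[
\lim_{\la\to\infty}\la^{-2}\mcm^{(1)}=|e|^2\langle p_2,p_2\rangle\,\big\langle p_0,\ \Pi^{(1)}_{q\to z}R_e\Pi^{(1)}_{x_1\to q}p\big\rangle.
\]
The second entry of the last bracket is nonzero. Choosing $p_0$ equal to it, we have $\mcm^{(1)}\neq0$ for large $\la$, and (1) follows.

In case (2) the same limit formula holds in $M^{(2)}$, where the squared length of the covector $e$ is $\Omega(q)^{-2}|e|^2$. As $p_0$ is arbitrary, \eqref{brt} follows from Proposition \ref{detect}(2).
\end{proof}

\subsection{The conformal class}
\begin{prop}\label{conformal}
There is a conformal diffeomorphism $\Psi:W^{(1)}\to W^{(2)}$ with $\Psi|_V=\Id$.
\end{prop}
\begin{proof}
\textbf{Step 1: Definition of $\Psi$.} Let $q\in W^{(1)}$ be the first meeting point of a pair. By Proposition \ref{broken}(1), the pair also meets in $M^{(2)}$. Its first meeting point $q'$ satisfies $q'\leq z$ for a dense set of $z\in V\cap\p I^+(q)$, and hence for all such $z$.

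Let $x\in I^+(q)\cap V$. The coordinate line through $x$ starts on $\Sigma_-$, outside $J^+(q)$. So it meets $V\cap\p I^+(q)$ before $x$, and therefore $q'\ll x$. Thus $I^+(q)\cap V\subset I^+(q')\cap V$, and in particular $q'\in W^{(2)}$. The same argument for the same pair, with the manifolds interchanged, gives
\begin{equation}\label{defpsi}
I^+(q)\cap V=I^+(q')\cap V.
\end{equation}
By Lemma \ref{inj} and symmetry, \eqref{defpsi} defines a bijection $\Psi:q\mapsto q'$ from $W^{(1)}$ to $W^{(2)}$. For $q\in V$ we can use a pair in a set $\mcu$ containing $q$, which shows that $\Psi(q)=q$.

\textbf{Step 2: Continuity.} Let $q_k\to q$ in $W^{(1)}$. Since $W^{(2)}$ is relatively compact, it suffices to show that any limit point $q^*$ of $\Psi(q_k)$ equals $\Psi(q)$. Passing to the limit in \eqref{defpsi}, we find $I^+(q)\cap V\subset J^+(q^*)$ and $I^+(q^*)\cap V\subset J^+(q)$. Taking interiors gives $I^+(q^*)\cap V=I^+(q)\cap V$. So $q^*=\Psi(q)$ by Lemma \ref{inj}.

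\textbf{Step 3: Smoothness and conformality.} Let $z\in\mco^+(q)$, and let $c$ be the past ray from $z$ through $q$. Near $z$, on both sides, its geodesic lies in $\p I^+(q)$, and so in $\p I^+(\Psi(q))$. As in the proof of Lemma \ref{inj} it follows that
\begin{equation}\label{onray}
\Psi(q)\in c^{(2)}.
\end{equation}
By (O3) we can choose two such rays $c_1,c_2$ which lie on different geodesics in $M^{(2)}$. By (O2) they extend to such rays $c_j(q';s)$ for $q'$ near $q$, depending smoothly on $q'$. Then
\[
\Psi(q')=c_1^{(2)}(q';s_1)=c_2^{(2)}(q';s_2),
\]
where $s_1,s_2$ are continuous in $q'$ by Step 2. The two tangents at $\Psi(q)$ are linearly independent. So the implicit function theorem, applied to two components of the last equation, shows that $s_1,s_2$ are smooth. Hence $\Psi$ is smooth, and by symmetry it is a diffeomorphism.

If $z\in\mco^+(q)$, then $z\in\mco^+(q')$ for all interior points $q'$ of the segment from $q$ to $z$. By \eqref{onray}, $\Psi$ maps this segment into a null geodesic. In view of (O2), $\Psi^*\hg^{(2)}$ vanishes on an open subset of the light cone of $\hg^{(1)}$ at $q$. It is therefore a multiple of $\hg^{(1)}$ at $q$, and the multiple is positive because the signatures agree.
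\end{proof}

\subsection{The conformal factor and the electromagnetic field}
We need an algebraic fact, which compensates for having only one kind of source.

\begin{lemma}\label{alg}
Let $E$ be a Euclidean space of dimension at least two, and let $Q$ be an isometry of $S_0^2E\oplus E$. Suppose that $p\neq0$ and $p'$ satisfy $QR_ep=R_ep'$ for all $e\in E\setminus\{0\}$. Then $Q$ preserves both summands.
\end{lemma}
\begin{proof}
Write $p=(h,\alpha)$ and $p'=(h',\alpha')$. The expression $|e|^4R_ep$ is a polynomial in $e$, congruent to $(4h(e,e)\,e\otimes e,0)$ modulo $|e|^2$. If $Q(k,b)=(k',b')$, then $\langle R_ep,(k,b)\rangle=\langle R_ep',(k',b')\rangle$. Hence $|e|^2$ divides
\[
h(e,e)k(e,e)-h'(e,e)k'(e,e).
\]
The polynomial $|e|^2$ is irreducible over $\R$, and it divides no nonzero trace free quadratic form.

If $h\neq0$, then $k'=0$ implies $k=0$, so $Q$ preserves the summand $E$. If $h=0$, we take $k'=h'$ and find $h'=0$. Then $Q(0,R_e\alpha)=(0,R_e\alpha')$ for all $e$. The vectors $R_e\alpha$ span $E$, so again $Q$ preserves $E$. Being an isometry, it also preserves the orthogonal complement.
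\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Let $\Psi$ be given by Proposition \ref{conformal}. For every $q\in W^{(1)}$ there are a pair and a point $z$ as in Proposition \ref{broken}. The transports and reflections in \eqref{brt} are isometries, so taking norms gives $\Omega(q)=1$. Thus $\Psi$ is an isometry. We use it to identify $W^{(1)}$ and $W^{(2)}$, and it remains to show that $H=\hF^{(1)}-\hF^{(2)}$ vanishes.

Let $q\in W$ and $z\in\mco^+(q)$, and let $\eta$ be the tangent of the segment from $q$ to $z$. Consider the isometry
\[
Q(q)=\big(\Pi^{(2)}_{q\to z}\big)^{-1}\Pi^{(1)}_{q\to z}
\]
of $\mcp_\eta$. Choose $x_1\in\mco^-(q)$ so that the tangent $\xi$ at $q$ of the ray from $x_1$ is not parallel to $\eta$. For every small nonzero $e\in E=\{\xi,\eta\}^\perp$, the covector
\[
\ell=\xi+e-\frac{|e|^2}{2\,\xi\cdot\eta}\,\eta
\]
is null and close to $\xi$. So it gives a pair with first meeting point $q$. By (O1), neither ray passes through $z$, and since $W$ is causally convex this holds in both manifolds. Therefore \eqref{brt} applies. For a fixed admissible $p\neq0$ it reads
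\[
Q(q)\,R_e\,\Pi^{(1)}_{x_1\to q}p=R_e\,\Pi^{(2)}_{x_1\to q}p.
\]
As $R_e$ depends only on the direction of $e$, Lemma \ref{alg} shows that $Q(q)$ preserves the gravitational and the electromagnetic summands.

The same holds at every point of the segment from $q$ to $z$. Along this segment \eqref{transp} gives
\[
2\hn_\eta Q=Q\,\mcb^{(1)}(\eta)-\mcb^{(2)}(\eta)\,Q,\qquad Q(z)=\Id.
\]
The left hand side preserves the two summands, while the right hand side sends each into the other. So both vanish. Hence $Q=\Id$ and $\mcb^{(1)}(\eta)=\mcb^{(2)}(\eta)$. By \eqref{mix}, the class of $H(\eta,\cdot)$ in $E_\eta$ is annihilated by every trace free symmetric tensor. Since $\dim E_\eta\geq2$, this class is zero. That is,
\[
H(\eta,\cdot)=c(\eta)\,\eta
\]
with a scalar $c(\eta)$.

By (O2) this holds for an open set of null covectors $\eta$ at $q$. If $\eta,\eta'$ in this set are not parallel, then $\eta\cdot\eta'\neq0$, and the antisymmetry of $H$ gives $c(\eta)+c(\eta')=0$. Using three pairwise non-parallel covectors we get $c=0$. An open subset of the light cone spans the cotangent space, so $H(q)=0$.
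\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Apart from the equality of the backgrounds on $V$, which is now assumed, the data entered only through Lemma \ref{compare}. When $\hF=0$, both transport and reflection preserve electromagnetic polarizations. So in Proposition \ref{broken} it suffices to use electromagnetic $p_0$, and then $f_0=(0,-J)$ with $\hn_aJ^a\equiv0$. We prove Lemma \ref{compare} for such $f_0$.

In both manifolds we use the experiments of Proposition \ref{exist} with controls $\sum\eps_ic_i$. The proof of claim (a) for $M^{(1)}$ then applies to both. Near $\overline U_0$ the coefficients $F_I$ with $|I|\leq2$ are negligible. Since $\hF=0$ and the coefficients of $\Phi_g$ are tempered, we have $(\Phi_g^*F)_{123}\equiv dA_{123}$ there. By the hypothesis, $A^{(2)}_{123}-A^{(1)}_{123}\equiv d\theta$ near $\overline U_0$ with a tempered $\theta$, and so $\mci^{(1)}\equiv\mci^{(2)}$. Proposition \ref{conformal} and \eqref{brt} now give the isometry $\Psi$ as before.
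\end{proof}

%==================================%
\end{document}
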